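\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hol}{\text{holomorphic}}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\rank}{rank}

\title{Rational points on finite covers of $\M_3$ and $\M_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

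\begin{document}

\begin{abstract}
We prove that each of $\M_3$ and $\M_4$ has a finite \'etale cover with only finitely many rational points over every number field, as predicted by Lang's conjecture. We also show that the number of curves of genus $3$ or $4$ over a number field with good reduction outside a finite set of primes is at most polynomial in the product of the norms of those primes. Both results come from explicit holomorphic $1$-forms, built from theta functions, which immerse the cover in an abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

The odd cohomology of moduli spaces of curves is closely tied to their arithmetic. The spaces $\Mb_{g,n}$ have good reduction everywhere, and they have no odd cohomology below degree $11$ \cite{AC,BFP}. Canning, Larson and Payne proved that $H^{11}(\Mb_{g,n})$ is nonzero only in genus $1$, where it comes from a holomorphic form, and they drew consequences for the number of curves over finite fields \cite{CLP}.

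Here we study the number of curves over number fields. For this purpose one passes to finite \'etale covers of $\M_g$, which may have bad reduction. The model is the modular curve of level $7$. It has three independent holomorphic $1$-forms, so by Faltings' theorem it has finitely many points over each number field. In higher genus, the covers given by sufficiently high level structures are hyperbolic \cite{Nadel}, and Lang's conjecture \cite{Lang} predicts the same finiteness. In genus $2$ a suitable cover is easy to find, by pulling back Fermat curves along the cross-ratios of the six branch points. For $g\geq 3$ this approach fails, because a finite \'etale cover of $\M_g$ has no nonconstant regular functions. We construct covers with the predicted finiteness in the next two genera.

\begin{thm}\label{finite}
Let $g=3$ or $4$. There is a finite \'etale cover $X\to\M_g$, with $X$ a geometrically connected variety over a number field $k_0$, such that $X(k)$ is finite for every finitely generated extension $k$ of $k_0$.
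\end{thm}

The same then holds for the cover $X\times_{\M_g}\M_{g,n}$ of $\M_{g,n}$, by Faltings' theorem for the fibers. One can also read Theorem~\ref{finite} as a Torelli-type statement: a curve of genus $3$ or $4$ over $k$ is determined geometrically, up to finitely many possibilities, by a Galois set of fixed finite size, namely its fiber in $X$. The earlier results in this direction that we know of are conditional on Lang's conjecture; see \cite{AV}.

Our second result is quantitative. The Shafarevich conjecture, proved by Faltings \cite{Faltings83}, says that there are finitely many curves of genus $g\geq2$ over a number field with good reduction outside a given finite set of primes. For hyperelliptic curves, the unit equation gives a polynomial bound on their number. We are not aware of an earlier polynomial bound for all curves of any genus $g\geq3$.

\begin{thm}\label{count}
Let $g=3$ or $4$, and let $k$ be a number field. There is a constant $c=c(k)$ with the following property. For every finite set $\Sigma$ of primes of $k$, the number of $k$-isomorphism classes of curves of genus $g$ with good reduction outside $\Sigma$ is at most
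\[
\Big(2\prod_{\mathfrak p\in\Sigma}\mathrm{N}\mathfrak p\Big)^{c}.
\]
\end{thm}

Both theorems follow from a geometric statement. Given a morphism $a\colon X\to A$ to an abelian variety, call an irreducible subvariety $Y\subset X$ \emph{flat} if $\dim Y>0$ and $a(Y)$ is dense in a translate of an abelian subvariety.

\begin{thm}\label{geom}
Let $g=3$ or $4$. There is a connected finite \'etale cover $X\to\M_g$, with $X$ a smooth quasi-projective variety, such that the map $a\colon X\to A$ to the Albanese variety of a smooth compactification is unramified. Every flat subvariety of $X$ is a curve of geometric genus at least $2$ contained in the hyperelliptic locus.
\end{thm}

\begin{rem}
In particular $H^1(X,\qq)\neq0$, so Ivanov's conjecture on finite index subgroups of mapping class groups \cite{Ivanov} does not hold in these two genera. By \cite{Hain}, the fundamental group of $X$ cannot contain the Torelli group. The applications need much more than the nonvanishing of $H^1$, namely control of the first and second derivatives of $a$ at every point.
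\end{rem}

These results have clear limits. They say nothing about $g\geq5$, and they bound the number of points but not their heights. They also leave open the question in \cite{CLP} of whether the low degree even cohomology of $\Mb_{g,n}$ is algebraic.

\subsection{Methods}
On a curve of genus $4$, suitable theta functions of level $3$ restrict to quadratic differentials, that is, to cotangent vectors to $\M_4$. On a curve of genus $3$, the same is true of theta functions of level $2$ multiplied by the section of an odd theta characteristic. We show that these cotangent vectors fit together into closed $1$-forms with finite monodromy. Closedness comes from the residue theorem, applied to the pullback of a theta function under $(p,z,y)\mapsto p+z-y$. The same residue computes the second fundamental form of $a$. In genus $4$, this form includes the $2\times2$ minors of the derivative of the period map. In genus $3$, it includes the polar quadrics of the cubic surface attached to a plane quartic with a bitangent.

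The construction is suggested by the topological twist of the $N=2$ minimal models \cite{EY}, written using chiral bosonization \cite{VV}. The associated $r$-spin class of Witten \cite{Witten} has codimension $(r-2)(g-1)/r$, which equals $1$ exactly when $(g,r)=(4,3)$ or $(3,4)$. This explains the restriction on the genus. No conformal field theory is used in the proofs. Our treatment of heat operators is in the spirit of Welters \cite{Welters}. Applying Faltings' theorem on subvarieties of abelian varieties to the Albanese map of a cover is a known strategy for ball quotients; see \cite{DR}.

\subsection{Structure of the paper}
Section~\ref{sec:theta} treats theta functions on a fixed curve. In Section~\ref{sec:forms}, we vary the curve and construct the $1$-forms and the cover $X$. Section~\ref{sec:flat} analyzes flat subvarieties and proves Theorem~\ref{geom}. Theorems~\ref{finite} and~\ref{count} are proved in Sections~\ref{sec:points} and~\ref{sec:count}.

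\subsection{Notations and conventions}
Until Section~\ref{sec:points} we work over $\cc$. For a smooth projective curve $C$ of genus $g$, we write $K$ for the canonical bundle and set $E=H^0(C,K)$. We regard $C$ as a subvariety of $P=\Pic^1(C)$, and omit tensor signs between line bundles. Teichm\"uller space is denoted $\T$ and the mapping class group $\Mod_g$. The cotangent space of $\T$ at $C$ is $H^0(C,K^2)$. For standard facts on theta functions and on moduli of curves, see \cite{BL} and \cite{ACG}.

\section{Theta functions on a fixed curve}\label{sec:theta}

\subsection{Restriction to the curve}
A line bundle on $P$ has \emph{level $m$} if it is algebraically equivalent to $m$ times a theta divisor. Restriction to $C$ is a bijection from line bundles of level $m$ on $P$ to line bundles of degree $mg$ on $C$. For $L\in\Pic^g(C)$, let $\theta_L$ be a section of level $1$ with divisor
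\[
\{M\in P: h^0(LM^{-1})>0\}.
\]
By Riemann's theorem, its line bundle restricts to $L$. The section $\theta_L|_C$ spans $H^0(L)$ if $h^0(L)=1$, and is zero otherwise. We write $F_C$ for the restriction to $C$ of a section $F$ on $P$.

\begin{lem}\label{surj}
Let $\N$ have level $m\geq2$, and let $N=\N|_C$. Then $H^0(\N)\to H^0(N)$ is surjective.
\end{lem}

\begin{proof}
Choose $L_1,\dots,L_{m-1}\in\Pic^g(C)$ general, and define $L_m$ by $L_1\cdots L_m=N$. Then $\theta_{L_1}\cdots\theta_{L_m}$ is a section of $\N$ that is nonzero on $C$. Its divisor on $C$ determines the $L_i$ up to finitely many choices. These divisors therefore form a family of dimension $(m-1)g=\dim|N|$.
\end{proof}

\subsection{Three-point functions}
Let $\mu\colon C^3\to P$ be the map $(p,z,y)\mapsto p+z-y$. If $\N$ has level $m$ and restriction $N$, then
\begin{equation}\label{pullback}
\mu^*\N\cong (N\boxtimes N\boxtimes K^mN^{-1})(m\Delta_{py}+m\Delta_{zy}-m\Delta_{pz}),
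\end{equation}
where the $\Delta$'s are the diagonals. It suffices to check this for $m=1$. In that case, Riemann's theorem and Serre duality show that the two sides agree on every curve obtained by fixing two of the three variables, and the seesaw principle applies.

On the locus $y=p$, both sides of \eqref{pullback} are canonically the pullback of $N$ from the factor $z$. We normalize the isomorphism to be the identity there. For a section $F$ of $\N$, let $\tilde F$ be the resulting meromorphic section of $N\boxtimes N\boxtimes K^mN^{-1}$. The assignment $F\mapsto\tilde F$ is multiplicative. If $p,z,y$ lie in one coordinate disc on which $N$ is trivialized, then
\begin{equation}\label{local}
\tilde F=\frac{(p-z)^m\,u(p,z,y)}{(y-p)^m(y-z)^m},\qquad u(p,z,p)=F_C(z),
\end{equation}
with $u$ holomorphic. The isomorphism \eqref{pullback} commutes with the exchange of $p$ and $z$ up to a sign. Evaluating at $p=z=y$ for a nonvanishing local section $F$ shows that $u$ is symmetric in $p$ and $z$. Hence
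\begin{equation}\label{sign}
\tilde F(z,p,y)=(-1)^m\tilde F(p,z,y).
\end{equation}

\begin{lem}\label{special}
Let $L\in\Pic^g(C)$ have $h^0(L)=2$. Let $s_1,s_2$ be a basis of $H^0(L)$, and let $\eta$ span $H^0(KL^{-1})$. Up to a nonzero scalar,
\[
\tilde\theta_L=W_L(p,z)\,\eta(y),\qquad\text{where } W_L(p,z)=s_1(p)s_2(z)-s_2(p)s_1(z).
\]
\end{lem}

\begin{proof}
Since $\theta_L$ vanishes on $C$, the section $\tilde\theta_L$ has no poles. It lies in $H^0(L)^{\otimes2}\otimes H^0(KL^{-1})$ and vanishes on $\Delta_{pz}$, so it is a multiple of $W_L\eta$. It is nonzero because $h^0(L(y))=2$ and $h^0(L(y-p-z))=0$ for general $y,p,z$.
\end{proof}

\subsection{A symmetric kernel}
From now on, $g\in\{3,4\}$ and $m=g-1$. If $g=4$, let $S=\OO_C$ and $h=1$. If $g=3$, let $S$ be an odd theta characteristic, and let $h$ span $H^0(S)$. In both cases,
\[
N=K^2S^{-1}=K^{(m+1)/2}
\]
has degree $mg$. Let $\N$ be the line bundle of level $m$ with restriction $N$, and define
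\[
V=H^0(S)\otimes H^0(\N),\qquad e\colon V\to H^0(K^2),\qquad e(h\otimes F)=hF_C.
\]
The pair $(V,e)$ depends canonically on $C$ and the isomorphism class of $S$.

\begin{lem}\label{span}
If $g=4$, then $e$ is surjective. If $g=3$, then $e$ has rank $4$, and its images for the $28$ choices of $S$ span $H^0(K^2)$.
\end{lem}

\begin{proof}
By Lemma~\ref{surj}, the image of $e$ is $hH^0(N)$. For $g=3$, choose odd theta characteristics $S,S'$ with disjoint effective divisors $D,D'$. These come from two bitangents, or from two disjoint pairs of Weierstrass points. The two images meet in $H^0(K^2(-D-D'))$, which has dimension $2$. So their sum has dimension $6$.
\end{proof}

For a local section $\phi(z)\,dz^w$ of $K^w$, set
\[
\mathcal L_p\phi=\frac{w\,\phi(z)}{(p-z)^2}+\frac{\phi'(z)}{p-z}.
\]
Fix a point $p$ and a coordinate near it. For $F\in H^0(\N)$, let $B_F(p,z)$ be the coefficient of $(y-p)^{2-m}$ in $\tilde F$. As a function of $z$, it is a section of $N$ that is holomorphic away from $p$. By \eqref{local}, it equals
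\[
\frac{m(m+1)\,u}{2(p-z)^2}-\frac{m\,u_y}{p-z}+\frac{u_{yy}}2
\]
evaluated at $y=p$. The identities $u(p,z,p)=F_C(z)$ and $u(p,z,z)=F_C(p)$ give $u_y=-F_C'$ at $p=z=y$. Thus
\begin{equation}\label{Bpole}
B_F=m\,\mathcal L_pF_C+\hol.
\end{equation}

In genus $3$ we also need a three-point function for $h$.

\begin{lem}\label{psi}
Let $g=3$. There is a totally antisymmetric meromorphic section $\psi$ of $S\boxtimes S\boxtimes S$ whose only poles are simple poles along the diagonals, with polar part $h(z)/(y-p)$ along $y=p$.
\end{lem}

\begin{proof}
Such sections exist locally. Near the small diagonal one may take
\begin{equation}\label{psilocal}
\frac{h(z)}{y-p}+\frac{h(p)}{z-y}+\frac{h(y)}{p-z}.
\end{equation}
Two local solutions differ by a holomorphic section, so the obstruction to a global solution lies in the sign-isotypic part of $H^1(C^3,S\boxtimes S\boxtimes S)$. By the K\"unneth formula, this part is $\bigwedge^2H^0(S)\otimes H^1(S)=0$.
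\end{proof}

By antisymmetry in $p$ and $y$, the expansion of $\psi$ at $y=p$ has no constant term:
\[
\psi=\frac{h(z)}{y-p}+(y-p)\,b(p,z)+\cdots.
\]
Here $b(p,\cdot)$ is a section of $S$ that is holomorphic away from $p$, and \eqref{psilocal} gives
\begin{equation}\label{bpole}
b=2\mathcal L_ph+\hol.
\end{equation}
For $g=4$, put $\psi=1$ and $b=0$.

For $f=h\otimes F\in V$, the product $\tilde F\psi$ is a meromorphic section of $K^2\boxtimes K^2\boxtimes K$. Define
\begin{equation}\label{Phi}
\Phi_f(p,z)=\Res_{y=p}\tilde F\psi=h(z)B_F(p,z)+b(p,z)F_C(z).
\end{equation}

\begin{prop}\label{sym}
The meromorphic section $\Phi_f$ of $K^2\boxtimes K^2$ is symmetric. It is holomorphic if $e(f)=0$.
\end{prop}

\begin{proof}
By \eqref{sign} and Lemma~\ref{psi}, the product $\tilde F\psi$ is antisymmetric in $p$ and $z$. As a $1$-form in $y$, its only poles are at $p$ and $z$. The residues there are $\Phi_f(p,z)$ and $-\Phi_f(z,p)$, and they sum to zero. The last claim follows from \eqref{Bpole} and \eqref{Phi}.
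\end{proof}

\section{Closed holomorphic $1$-forms}\label{sec:forms}

\subsection{Adapted frames}
We now let $C$ vary in $\T$, with $S$ varying continuously. Let $\Gamma\subset\Mod_g$ be the stabilizer of $S$. The spaces $V$ form a $\Gamma$-equivariant vector bundle, and $e$ sends its sections to holomorphic $1$-forms on $\T$.

Translating a line bundle of level $m$ and restricting it to $C$ gives a surjective \'etale map $\Pic^0(C)\to\Pic^{mg}(C)$. So, locally on $\T$, we can identify $P$ holomorphically with $\cc^g/(\zz^g+\tau\zz^g)$ in such a way that $H^0(\N)$ has the basis
\[
\vartheta_\alpha(\xi,\tau)=\sum_{n\in\alpha+\zz^g}\exp(\pi i m\,n^t\tau n+2\pi i m\,n^t\xi),\qquad \alpha\in\tfrac1m\zz^g/\zz^g.
\]
Call a local frame of $V$ \emph{adapted} if it is obtained from a frame $(h\otimes\vartheta_\alpha)$ by a constant matrix and a nowhere vanishing scalar function.

This notion has an intrinsic description. Let $H$ be the group of elements of order dividing $2m$ in the theta group of $\N$. It is finite and acts irreducibly on $V$, by constant matrices in the frame $(h\otimes\vartheta_\alpha)$. By Schur's lemma, a frame is adapted exactly when $H$ acts by constant matrices. In particular, the notion is independent of choices and is preserved by $\Gamma$.

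\subsection{Schiffer variations}
Let $U\subset C$ be the set of points at which the global sections of $\N$ generate all $1$-jets of $\N$ on $P$. Its complement is finite, because $|\N|$ embeds $P$ when $m=3$ and embeds the Kummer variety when $m=2$.

Write $\xi(z)\in\cc^g$ for a local lift of the inclusion $C\subset P$. By an \emph{operator with symbol $\sigma$} on an open subset of $C$, we mean a map from sections of $\N$ to sections of $N$ that is locally of the form
\begin{equation}\label{operator}
F\longmapsto\Big(\sum\sigma_{ij}\partial_i\partial_jF+\sum\beta_i(z)\partial_iF+\beta_0(z)F\Big)(\xi(z)).
\end{equation}
Here $\sigma$ is a constant symmetric matrix, and the $\beta_i$ are holomorphic.

\begin{lem}\label{unique}
Let $R\colon H^0(\N)\to H^0(N)$ be a linear map. Suppose that, outside a small closed disc in $U$, it is given by an operator with symbol $\sigma$. Then $R$ is a scalar multiple of the restriction map.
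\end{lem}

\begin{proof}
On a slightly larger disc in $U$, view $R-\sum\sigma_{ij}\partial_i\partial_j$ as a bundle map $H^0(\N)\otimes\OO\to N$. It vanishes on the kernel of the surjection to $1$-jets over an annulus, hence over the whole disc. So $R$ has the form \eqref{operator} near every point of $C$. Since $U$ is dense, the coefficients $\beta_i$ are uniquely determined, and they are holomorphic functions on the universal cover of $C$.

Consider a deck transformation that shifts $\xi$ by $l+\tau n$. By the transformation law of the $\vartheta_\alpha$, it shifts $\beta=(\beta_1,\dots,\beta_g)$ by the constant $4\pi i m\,\sigma n$. Each $d\beta_i$ with $i\geq1$ is thus a holomorphic $1$-form on $C$ with vanishing $A$-periods, so it is zero. Hence $\sigma=0$ and $\beta$ is constant. The same transformation now shifts $\beta_0$ by $2\pi i m\,\beta^tn$. It follows in the same way that $\beta=0$ and that $\beta_0$ is constant.
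\end{proof}

Let $t$ be a coordinate centered at $p\in C$. The \emph{Schiffer variation} $C_s$ at $p$ is obtained by removing a small disc around $p$ and gluing in a disc with coordinate $t'=t+s/t$. With the usual normalization, its tangent vector $v_p$ at $s=0$ is the functional $\phi\,dt^2\mapsto\phi(p)$ on $H^0(K^2)$.

The family $C_s$ is constant outside the disc. There, a holomorphic family of sections $\phi_s$ of $K^w$ has a derivative $\dot\phi$ at $s=0$. Differentiating $\phi_s(t')(dt')^w$ shows that $\dot\phi$ extends meromorphically to $C$, with
\begin{equation}\label{dotpole}
\dot\phi=\frac{\phi'}{t}-\frac{w\phi}{t^2}+\hol=-\mathcal L_p\phi+\hol.
\end{equation}

\begin{lem}\label{variation}
Fix an adapted frame and a point $p\in U$ with a coordinate. There is a number $\gamma(p)$ such that, for every constant linear combination $f$ of the frame, the derivative of $q=e(f)$ along the Schiffer variation at $p$ is
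\[
\dot q(z)=-\tfrac1m\Phi_f(p,z)+\gamma(p)\,q(z).
\]
\end{lem}

\begin{proof}
Write $f=h\otimes F$. Outside the disc, $F_{C_s}$ is locally of the form $G(z,s)\,\vartheta(\xi(z,s),\tau(s))$. Here $\vartheta$ is a constant combination of the $\vartheta_\alpha$, and $G$ is a nowhere vanishing function independent of $f$. By the heat equation, $F\mapsto\dot F_C$ is an operator with symbol $\dot\tau/4\pi im$.

The map $F\mapsto B_F(p,\cdot)$ is also an operator with constant symbol, namely $\frac12\xi'(p)\xi'(p)^t$. Indeed, it is obtained by differentiating $F(\xi(p)+\xi(z)-\xi(y))$, multiplied by a fixed function, twice in $y$.

By \eqref{Bpole} and \eqref{dotpole}, the section $\dot F_C+\frac1mB_F$ is holomorphic on $C$. Lemma~\ref{unique} shows that it equals $\gamma_1F_C$, with $\gamma_1$ independent of $F$. Similarly, $\dot h+\frac1mb$ is a holomorphic section of $S$, by \eqref{bpole} and \eqref{dotpole}, so it equals $\gamma_2h$. The lemma follows from \eqref{Phi}, with $\gamma(p)=\gamma_1+\gamma_2$.
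\end{proof}

\subsection{Closedness and monodromy}
If a closed $1$-form vanishes at a point, its local primitive has a well-defined Hessian there. We call this the Hessian of the form.

\begin{prop}\label{closed}
There is a $\Gamma$-invariant space $\VV$ of sections of $V$ over $\T$, mapping isomorphically to each fiber, with the following properties.
\begin{enumerate}
\item For every $f\in\VV$, the $1$-form $e(f)$ is closed.
\item The group $\Gamma$ acts on $\VV$ through a finite quotient.
\item If $f\in\VV$ and $e(f)$ vanishes at $C$, then its Hessian there is $-\frac1m\Phi_f\in\Sym^2H^0(K^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with an adapted frame, and let $f$ range over its constant linear combinations. Perform Schiffer variations at distinct points $p_1,p_2\in U$ simultaneously, and write the pullback of $e(f)$ as $a_1ds_1+a_2ds_2$. Then $a_2(s_1,0)$ is the value at $p_2$ of the quadratic differential $e(f)$ on $C_{(s_1,0)}$. By Lemma~\ref{variation},
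\begin{equation}\label{partial}
\frac{\partial a_2}{\partial s_1}(0)=-\tfrac1m\Phi_f(p_1,p_2)+\gamma(p_1)\,e(f)(v_{p_2}).
\end{equation}
Since $\Phi_f$ is symmetric, we obtain
\[
de(f)(v_{p_1},v_{p_2})=\gamma(p_1)\,e(f)(v_{p_2})-\gamma(p_2)\,e(f)(v_{p_1}).
\]
Fix $p_2$ and $f$ with $e(f)(v_{p_2})=1$. The identity shows that $\gamma(p_1)$ is the value on $v_{p_1}$ of a fixed cotangent vector $\gamma$, for all $p_1\in U\smallsetminus\{p_2\}$. The vectors $v_{p_1}$ span the tangent space, so
\[
de(f)=\gamma\wedge e(f)\qquad\text{for all } f.
\]
By Lemma~\ref{span}, the forms $e(f)$ span a space of dimension at least $4$ at every point. Hence this equation determines $\gamma$ uniquely, and $\gamma$ is a holomorphic $1$-form. Differentiating gives $d\gamma\wedge e(f)=0$ for all $f$, which forces $d\gamma=0$. Writing $\gamma=d\log\varphi$ and dividing the frame by $\varphi$, we obtain an adapted frame whose image under $e$ consists of closed forms.

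Two such frames differ by a constant matrix and a scalar function $\varphi$. Then $d\varphi\wedge e(f)=0$ for all $f$, so $\varphi$ is constant. These frames therefore define a $\Gamma$-equivariant local system on the simply connected space $\T$. Let $\VV$ be its space of global sections. Then (1) holds, and (3) follows from \eqref{partial}.

The image of $\Gamma$ in $\mathrm{GL}(\VV)$ normalizes the finite irreducible group $H$, so it is finite modulo scalars. For $g\geq3$, a finite index subgroup of $\Mod_g$ that contains the Torelli group has finite abelianization \cite{Hain}. This applies to $\Gamma$, so the determinant also has finite image. This proves (2).
\end{proof}

\subsection{The cover and its Albanese map}
Let $\Gamma_0\subset\Mod_g$ be the subgroup that fixes every choice of $S$, acts trivially on each of the resulting spaces $\VV$, and acts trivially on $H_1(C,\zz/25)$. It is torsion-free and has finite index. Thus $X=\T/\Gamma_0$ is a smooth quasi-projective variety, finite \'etale over $\M_g$. The forms $e(f)$, for $f\in\VV$, descend to $X$. Let $\overline X$ be a smooth projective compactification, with Albanese variety $A$, and let $a\colon X\to A$ be the Albanese map.

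\begin{prop}\label{alb}
Every closed holomorphic $1$-form on $X$ is pulled back from $A$, and $a$ is unramified.
\end{prop}

\begin{proof}
Since $g\geq3$, the normalization in $X$ of the Satake compactification of $\M_g$ is a normal projective variety in which the complement of $X$ has codimension at least $2$. Hence holomorphic functions on $X$ are constant. Moreover, a general complete intersection curve $B$ is a smooth projective curve in $X$, and $H^1(X)\to H^1(B)$ is injective by the Lefschetz theorem \cite{GM}. So $H^1(X)$ is pure of weight $1$, and equals $H^1(\overline X)$.

Let $\omega$ be a closed holomorphic $1$-form on $X$. Write its class as $[\alpha]+[\overline\beta]$, with $\alpha$ and $\beta$ holomorphic on $\overline X$. Hodge theory on $B$ gives $\beta|_B=0$, so $\beta=0$. Then $\omega-\alpha$ is the differential of a holomorphic function, so $\omega=\alpha$. Finally, the forms $e(f)$ span every cotangent space of $X$ by Lemma~\ref{span}, so $a$ is unramified.
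\end{proof}

\section{Flat subvarieties}\label{sec:flat}

Call a tangent vector $v\in H^0(K^2)^\vee$ \emph{null} if $\Phi_f(v,v)=0$ for every choice of $S$ and every $f\in V$ with $e(f)=0$.

\begin{lem}\label{null}
At a general point of a flat subvariety $Y$, every tangent vector to $Y$ is null.
\end{lem}

\begin{proof}
Suppose $a(Y)$ is dense in a translate of $A'\subset A$. At a general point $y$, the map $da$ identifies $T_yY$ with the Lie algebra of $A'$. A translation-invariant form whose pullback vanishes at $y$ therefore pulls back to zero on all of $Y$. Its primitive is constant along $Y$, so its Hessian vanishes on $T_yY$. Now apply Propositions~\ref{closed}(3) and~\ref{alb}.
\end{proof}

\subsection{Genus $4$}
Here $V=H^0(\N)$. A tangent vector $v$ defines the symmetric form $(\omega,\omega')\mapsto v(\omega\omega')$ on $E$, which is the derivative of the period map along $v$.

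\begin{lem}\label{rankone}
Let $g=4$. If $v$ is null, then the associated form on $E$ has rank at most $1$.
\end{lem}

\begin{proof}
Choose general points $x_1,\dots,x_4\in C$, and set
\[
L_1=K(-x_1-x_2),\qquad L_2=K(-x_3-x_4),\qquad L_3=\OO(x_1+x_2+x_3+x_4).
\]
Then $f=\theta_{L_1}\theta_{L_2}\theta_{L_3}$ lies in $V$, and $e(f)=0$. Let $\eta_i$ span $H^0(KL_i^{-1})$ for $i=1,2$. Since $h^0(L_3)=1$, we may assume that $\theta_{L_3}$ restricts to $\eta_1\eta_2$. By Lemma~\ref{special}, up to a nonzero scalar,
\[
\Phi_f=W_{L_1}W_{L_2}\cdot(\eta_1\eta_2)(p)\,(\eta_1\eta_2)(z)=\rho_1(p,z)\,\rho_2(p,z),
\]
where $\rho_i\in\bigwedge^2E$ spans $\bigwedge^2H^0(L_i)$.

Under an isomorphism $\bigwedge^2E\cong\bigwedge^2E^\vee$ given by a volume form, $\rho_1$ corresponds to the secant line through $x_1$ and $x_2$. The canonical image is nondegenerate, so these elements span $\bigwedge^2E$. Hence $v\otimes v$ kills $\rho(p,z)\rho'(p,z)$ for all $\rho,\rho'\in\bigwedge^2E$. For $\rho=\omega_1\wedge\omega_2$ and $\rho'=\omega_3\wedge\omega_4$, this says that
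\[
v(\omega_1\omega_3)\,v(\omega_2\omega_4)-v(\omega_1\omega_4)\,v(\omega_2\omega_3)=0.\qedhere
\]
\end{proof}

\begin{prop}\label{g4}
If $g=4$, every flat subvariety $Y$ is a curve contained in the hyperelliptic locus.
\end{prop}

\begin{proof}
The period map has finite fibers on $Y$, so it is an immersion at a general point. A linear space of symmetric forms of rank at most $1$ has dimension at most $1$. Thus $Y$ is a curve, by Lemmas~\ref{null} and~\ref{rankone}. Suppose that the curve $C$ at a general point of $Y$ is not hyperelliptic, and let $v\neq0$ be tangent to $Y$ there.

We need more Hessians. Let $L$ and $\eta$ be as in Lemma~\ref{special}, and take $f=\theta_LG\in V$, where $G$ has level $2$. By Lemma~\ref{surj}, $G_C$ can be any section of $K^2L^{-1}$. Lemma~\ref{special} and \eqref{local} give
\begin{equation}\label{single}
\Phi_f=W_L\Psi,\qquad \Psi=\Res_{y=p}\eta(y)\tilde G=-\frac{2\,\eta(p)G_C(z)}{p-z}+\hol,
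\end{equation}
and $\Psi$ is holomorphic away from the diagonal.

\medskip
\textit{Step 1: $v$ is not a multiple of any $v_p$.}
Take $L=K(-x_1-x_2)$ with $x_1,x_2$ general. Since $h^0(K(-2p))=2$, we have $h^0(L(-2p))=0$, so the Wronskian of $H^0(L)$ is nonzero at $p$. Also $\eta(p)\neq0$. The bundle $K^2L^{-1}$ has degree $2g$, so we can choose $G_C(p)\neq0$. Then $\Phi_f(p,p)\neq0$ by \eqref{single}, and $v_p$ is not null.

\medskip
\textit{Step 2: a residue formula.}
By Lemma~\ref{rankone} and Noether's theorem, $v$ is given by evaluating quadrics at a point of the quadric surface containing the canonical curve. This point lies on a line in that surface, which cuts out a divisor $D$ of degree $3$ on $C$. Both $|D|$ and $|K-D|$ are base point free pencils. A quadric containing $D$ contains the line, so $v$ vanishes on $H^0(K^2(-D))$.

Let $s,s'$ be a basis of $H^0(\OO(D))$ with divisors $D$ and $D'$, and put $t=s/s'$. There is a section $\nu$ of $K^{-1}|_D$ such that
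\[
v(\phi)=\Res_D\frac{\nu\phi}{t},
\]
where $\Res_D$ is the sum of the residues at the points of $D$. Take $L=\OO(D+x)$ with $x$ general, and let $s_x$ be the canonical section of $\OO(x)$. Then $h^0(L)=2$ and
\[
W_L=(s_xs')(p)\,(s_xs')(z)\,\big(t(p)-t(z)\big).
\]
This vanishes on the scheme $D\times D$, so only the pole in \eqref{single} contributes to $\Phi_f(v,v)$. Near a point of multiplicity $j$ in $D$, choose a coordinate in which $t(z)=z^j$. Expanding $(p^j-z^j)/(p-z)$ gives, for holomorphic $\alpha$ and $\beta$,
\[
\Res_{p=0}\Res_{z=0}\frac{t(p)-t(z)}{p-z}\cdot\frac{\alpha(p)\beta(z)}{t(p)t(z)}=\Res_{z=0}\frac{\alpha\beta}{t}.
\]
Consequently,
\[
\Phi_f(v,v)=-2\Res_D\frac{\nu^2\omega\phi}{t},\qquad\text{where }\omega=s_xs'\eta\text{ and }\phi=s_xs'G_C.
\]
The section $s_x\eta$ is a general section of $K(-D)$, so the $1$-form $\omega$ has no zeros on $D$. Since $v$ is null, we conclude that
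\begin{equation}\label{kills}
\Res_D\frac{\nu^2\omega\phi}{t}=0\qquad\text{for all }\phi\in H^0(K^2(-D'-x)).
\end{equation}

\medskip
\textit{Step 3: $\nu^2=0$.}
First suppose $K\not\cong\OO(2D)$. Then $h^0(K^{-1}(D+D'+x))=0$ for general $x$. By Serre duality, $H^0(K^2(-D'-x))$ surjects onto $K^2|_D$, and \eqref{kills} gives $\nu^2=0$.

Now suppose $K\cong\OO(2D)$. Then $s_x\eta$ is a combination of $s$ and $s'$, so $\omega|_D$ is a nonzero constant multiple of $s'^2|_D$. Varying $x$ in \eqref{kills}, we see that $\nu^2s'^2/t$ annihilates all of $H^0(K^2(-D'))$. By Serre duality, it is the polar part along $D$ of a global section of $K^{-1}(D+D')$. Such a section is a multiple of $1/(ts'^2)$. Thus $(\nu s'^2)^2$ equals a constant $\lambda^2$ in $\OO_D$, and
\[
v(s'^2dt)=\Res_D\,\nu s'^2\,\frac{dt}{t}=\lambda\sum_{p\in D}\pm\operatorname{mult}_p(D).
\]
The last sum is odd. On the other hand, we are at a general point of $Y$, so both sections of the theta characteristic $\OO(D)$ deform along $Y$. This implies that $v$ kills their Wronskian $s'^2dt$, as in \cite{Nagaraj}. Indeed, if $v$ is represented by a cocycle $\chi(z)\partial_z$, then the obstruction to deforming a section $s_1$ is the class of $\chi\,\partial_zs_1+\frac12s_1\partial_z\chi$. Its Serre pairing with a section $s_2$ is $\frac12v(s_2\,ds_1-s_1\,ds_2)$. Hence $\lambda=0$, and again $\nu^2=0$.

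\medskip
Since $\deg D=3$, the equation $\nu^2=0$ means that $\nu$ is supported at a single multiple point $p$ of $D$, and that $\nu/t$ has at most a simple pole there. So $v$ is a multiple of $v_p$, contradicting Step~1.
\end{proof}

\subsection{Genus $3$}
Fix $S$, and let $\boldsymbol\omega=(\omega_1,\omega_2,\omega_3)$ be a basis of $E$. Define
\[
\mathsf C(p,z,x)=\det\big(\boldsymbol\omega(p),\boldsymbol\omega(z),\boldsymbol\omega(x)\big)\,\psi(p,z,x).
\]
This is symmetric and holomorphic, so it lies in $\Sym^3H^0(N)$, where $N=KS$. We view it as a cubic form on $H^0(N)^\vee$. For a tangent vector $v$, let $\overline v\in H^0(N)^\vee$ be the functional $\phi\mapsto v(h\phi)$.

\begin{lem}\label{polar}
If $v$ is null, then all first partial derivatives of $\mathsf C$ vanish at $\overline v$.
\end{lem}

\begin{proof}
Let $x$ be general, and put $L=K(-x)$, $L'=S(x)$ and $f=h\otimes\theta_L\theta_{L'}$. Then $e(f)=0$. In Lemma~\ref{special} we have $\eta=s_x$, and $\theta_{L'}$ restricts to $hs_x$. As in \eqref{single}, we find
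\[
\Phi_f=W_L(p,z)\,h(z)\,\Psi,\qquad \Psi=-\frac{s_x(p)\,(hs_x)(z)}{p-z}+\hol,
\]
with $\Psi$ holomorphic away from the diagonal. By symmetry, $\Phi_f$ is also divisible by $h(p)$. No zero of $h$ is a base point of $L$, so
\[
\Phi_f=W_L(p,z)\,h(p)h(z)\,\Psi',
\]
where $\Psi'$ is a nonzero antisymmetric section of $(L'\boxtimes L')(\Delta)$. Such a section is determined by its residue in $H^0(\OO(2x))=\cc$, because $\bigwedge^2H^0(L')=0$. Hence $\Psi'$ is proportional to $\psi(\cdot,\cdot,x)$, and $\Phi_f$ is a nonzero multiple of $h(p)h(z)\mathsf C(p,z,x)$. So $\mathsf C(\overline v,\overline v,x)=0$ for general $x$. The evaluations at these points span $H^0(N)^\vee$.
\end{proof}

\begin{prop}\label{g3}
If $g=3$, every flat subvariety $Y$ is a curve contained in the hyperelliptic locus.
\end{prop}

\begin{proof}
Let $C$ be the curve at a general point $y\in Y$. Complete the sections $X_i=h\omega_i$ to a basis $X_1,X_2,X_3,Z$ of $H^0(N)$. They define a nondegenerate morphism $C\to\pp^3$, which sends the zeros of $h$ to $o=(0:0:0:1)$. Letting $z$ tend to $p$ gives
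\begin{equation}\label{gradient}
\mathsf C(p,p,x)=\pm\det\big(\boldsymbol\omega(p),\boldsymbol\omega'(p),\boldsymbol\omega(x)\big)\,h(x).
\end{equation}
Up to a scalar, this is the differential of $\mathsf C$ at the image of $p$. It vanishes at $x=p$ and is a combination of the $X_i$. Hence $\mathsf C$ and $\partial\mathsf C/\partial Z$ both vanish on the image of $C$. In particular $\mathsf C(o)=0$, so
\[
\mathsf C=G_1Z^2-2G_2Z+G_3,
\]
where $G_j$ is a form of degree $j$ in the $X_i$. The identity
\begin{equation}\label{disc}
G_1\mathsf C=(G_1Z-G_2)^2-(G_2^2-G_1G_3)
\end{equation}
shows that $G_2^2-G_1G_3$ vanishes on the canonical image of $C$.

\medskip
\textit{Case 1: $C$ is not hyperelliptic.}
Then \eqref{gradient} is nonzero for every $p$. So the cubic surface is smooth at $o$, and $G_1\neq0$. If $G_2^2=G_1G_3$, then $\mathsf C$ is a product of linear forms, which is impossible since the image of $C$ is nondegenerate. Thus $G_2^2-G_1G_3$ is the equation of the smooth plane quartic $C$. By \eqref{disc}, a singular point of the cubic other than $o$ would project to a singular point of this quartic. The cubic is therefore smooth.

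By Lemma~\ref{polar}, a null vector $v$ has $\overline v=0$ for every $S$. Then $v=0$ by Lemma~\ref{span}, contradicting Lemma~\ref{null}.

\medskip
\textit{Case 2: $C$ is hyperelliptic.}
The zeros of $h$ are Weierstrass points, where \eqref{gradient} vanishes. So $G_1=0$. It follows that $G_2$ and $G_3$ vanish on the canonical image, a smooth conic $Q=0$. Hence $\mathsf C$ is the product of $Q$ and a nonzero linear form, and its singular points satisfy $Q=0$. Since the conic contains no line, Lemma~\ref{polar} shows that the image of $T_yY$ in $(h^2E)^\vee$ has dimension at most $1$.

The tangent space to the hyperelliptic locus is dual to the space of binary quartics. Let $\epsilon_1,\dots,\epsilon_8$ be the evaluations at the branch points. Any five of them are linearly independent. The odd theta characteristics correspond to the pairs $\{i,j\}$, and the annihilator of $h^2E$ is $\langle\epsilon_i,\epsilon_j\rangle$. A plane in $T_yY$ would thus meet every $\langle\epsilon_i,\epsilon_j\rangle$ nontrivially. Using disjoint pairs, we see that it would lie in the span of any four of the $\epsilon_i$. These spans have zero intersection, so $\dim Y=1$.
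\end{proof}

\subsection{Proof of Theorem~\ref{geom}}
By Propositions~\ref{alb}, \ref{g4} and~\ref{g3}, it remains to show that $X$ contains no curve of geometric genus at most $1$. This is a standard use of the level structure.

Suppose $B$ is the smooth projective model of such a curve. The family of curves over its generic point has a level $25$ structure, so it extends to a stable family over $B$. This family is not isotrivial, so its Hodge bundle has degree $\lambda>0$. Let $n$ be the number of fibers that are not of compact type. The Arakelov inequality \cite{FaltingsAr} gives
\[
\lambda\leq\tfrac g2\,(2g(B)-2+n)\leq2n.
\]
The dual graph of each of these $n$ fibers contains a cycle. The local monodromy is trivial modulo $25$, so by the Picard--Lefschetz formula the thicknesses of the nodes on this cycle sum to a positive multiple of $25$. The boundary degree $\delta$ of the family is therefore at least $25n$. Noether's formula and the nefness of the relative dualizing sheaf give $12\lambda\geq\delta$. Hence $25n\leq12\lambda\leq24n$, so $\lambda=0$, a contradiction. \qed

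\section{Application to rational points}\label{sec:points}

Finite \'etale covers of $\M_g$ descend from $\cc$ to $\overline\qq$. We may thus assume that $X\to\M_g$ and $a\colon X\to A$ are defined over a number field $k_0\subset\cc$.

We use two theorems of Faltings over a finitely generated field $k\subset\cc$. A curve of genus at least $2$ has finitely many $k$-points \cite{Faltings83,FW}. An irreducible closed subvariety of an abelian variety in which the $k$-points are Zariski dense is a translate of an abelian subvariety \cite{Faltings94}.

\begin{proof}[Proof of Theorem~\ref{finite}]
Embed $k$ in $\cc$ over $k_0$. If $X(k)$ is infinite, its Zariski closure has an irreducible component $Y$ of positive dimension. The $k$-points are dense in $Y$, so $Y$ is defined over $k$, and they are dense in the closure of $a(Y)$. Thus $Y$ is flat. By Theorem~\ref{geom}, it is a curve of geometric genus at least $2$, so $Y(k)$ is finite. This is a contradiction.
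\end{proof}

\section{Application to counting curves}\label{sec:count}

Let $Z$ be an irreducible closed subvariety of $A_{\overline\qq}$, and let $Z'$ be the union of the translates of positive-dimensional abelian subvarieties contained in $Z$. We use the following two results.
\begin{enumerate}
\item (Kawamata \cite{Kawamata}.) The set $Z'$ is closed, and $Z'\neq Z$ if $Z$ has finite stabilizer in $A$.
\item (R\'emond \cite{Remond}.) There is a constant $c=c(A,Z)$ such that a subgroup of $A(\overline\qq)$ of finite rank $r$ has at most $c^{1+r}$ points in $Z\smallsetminus Z'$.
\end{enumerate}
Let $X^\circ\subset X$ be the non-hyperelliptic locus. By Theorem~\ref{geom}, it has no flat subvarieties.

\begin{lem}\label{rank}
There is a constant $c$ such that $\#X^\circ(L)\leq c^{1+\rank A(L)}$ for every number field $L\supset k_0$.
\end{lem}

\begin{proof}
We prove such a bound for every irreducible subvariety $Y\subset X^\circ_{\overline\qq}$, by induction on its dimension. The case of a point is trivial. Otherwise, let $Z$ be the closure of $a(Y)$.

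Suppose that $Z$ is stabilized by a positive-dimensional abelian subvariety $A'$. Since $a(Y)$ contains a dense open subset of $Z$, some component of $Y\cap a^{-1}(z+A')$ dominates $z+A'$ for general $z\in Z$. This component is flat, a contradiction. So $Z'$ is a proper closed subset of $Z$.

The fibers of $a$ are finite and of bounded size. R\'emond's theorem therefore gives the required bound on $Y\smallsetminus a^{-1}(Z')$. The inductive hypothesis applies to the components of $Y\cap a^{-1}(Z')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Put $\mathbf N=2\prod_{\mathfrak p\in\Sigma}\mathrm N\mathfrak p$, so that $2^{\#\Sigma}\leq\mathbf N$. All implied constants depend only on $k$. Fix a sufficiently large integer $d$, independent of $\Sigma$. Call a number field $L\supset kk_0$ \emph{admissible} if $[L:\qq]\leq d$ and $L$ is unramified at the primes not dividing $d!\,\mathbf N$.

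The exponent of a prime in the discriminant of $L$ is bounded in terms of $d$, so admissible fields have discriminant at most $\mathbf N^{O(1)}$. The number of fields of bounded degree and discriminant at most $T$ is polynomially bounded in $T$ \cite{Schmidt}. Hence there are at most $\mathbf N^{O(1)}$ admissible fields.

For admissible $L$, the field $L(A[2])$ has bounded degree and discriminant at most $\mathbf N^{O(1)}$. By Minkowski's bound, its class number is at most $\mathbf N^{O(1)}$. It has boundedly many places that are infinite, divide $2$, or are bad for the fixed abelian variety $A$. Descent by $2$ over this field thus gives $\rank A(L)=O(\log\mathbf N)$. By Lemma~\ref{rank},
\begin{equation}\label{bound}
\#X^\circ(L)\leq\mathbf N^{O(1)}.
\end{equation}

Let $C$ be a curve of genus $g$ over $k$ with good reduction outside $\Sigma$. The cover $X\to\M_g$ extends to a finite \'etale cover over the ring of integers of $k_0$, after inverting a fixed integer. So the fiber over $C$ has a point over an admissible field. By \eqref{bound}, the non-hyperelliptic curves $C$ fall into at most $\mathbf N^{O(1)}$ geometric isomorphism classes.

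If $C$ is hyperelliptic, its Weierstrass points are defined over an admissible field $L$, and they remain distinct modulo every prime not above $2$ or $\Sigma$. Place three branch points at $0,1,\infty$. For each remaining branch point $x$, both $x$ and $1-x$ are units at all such primes. By Evertse's theorem \cite{Evertse}, there are at most $3\cdot7^{[L:\qq]+2s}$ such $x$, where $s$ is the number of places of $L$ above $\infty$, $2$ and $\Sigma$. This again gives at most $\mathbf N^{O(1)}$ geometric isomorphism classes.

It remains to count twists. Suppose $C$ and $C'$ are geometrically isomorphic and have good reduction outside $\Sigma$. The scheme of isomorphisms between their smooth models is finite and unramified, and its generic fiber has degree at most $84(g-1)$. So $C$ and $C'$ become isomorphic over an admissible field $L$ that is Galois over $k$. For fixed $C$ and $L$, the number of such $C'$ is at most $(84(g-1))^d$. The theorem follows.
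\end{proof}

\end{document}
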